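\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\numberwithin{equation}{section}
\newcommand{\Zz}{\mathbb Z}\newcommand{\Rr}{\mathbb R}\newcommand{\Cc}{\mathbb C}
\newcommand{\Ee}{\mathbb E}\newcommand{\Pp}{\mathbb P}
\newcommand{\de}{\,\mathrm d}
\DeclareMathOperator{\diam}{diam}\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Arg}{Arg}

\title{The Nelson--Kosterlitz inequality\\ for two-dimensional superfluids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the superfluid stiffness of a two-dimensional system, divided by the temperature, is either zero or at least $2/\pi$. For bosons this is the inequality $\rho_{\rm s}\lambda^2\ge4$ of Nelson and Kosterlitz, with the predicted constant. The result holds in the ergodic Gibbs states of general $U(1)$-symmetric lattice models with smooth, exponentially decaying interactions. These include the $|\psi|^4$ theory of the dilute Bose gas and arrays of quantum rotors. It also holds for quantum lattice Bose gases in a semiclassical regime. No correlation inequality is used. The proof compares the free energy of a vortex with the information that a superfluid contains about its position.
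\end{abstract}

\section{Introduction and main result}

\subsection{Introduction}

A Bose gas in the plane does not condense at positive temperature. It is nevertheless expected to become superfluid, by the mechanism of Berezinskii \cite{B71} and of Kosterlitz and Thouless \cite{KT73}. For the dilute gas with density $\rho$ and scattering length $a$, Deuchert, Mayer and Seiringer \cite{DMS20} and Mayer and Seiringer \cite{MS20} found a trace of this transition in the free energy. In units where the kinetic energy is $-\Delta$, they proved
\begin{equation}\label{DMS}
f=f_0+\frac{4\pi\,(2\rho^2-\rho_*^2)}{|\ln a^2\rho|}\,(1+o(1)),\qquad
\rho_*=\rho\Big[1-\frac{\beta_{\rm c}}{\beta}\Big]_+,\qquad
\beta_{\rm c}=\frac{\ln|\ln a^2\rho|}{4\pi\rho},
\end{equation}
where $f_0$ is the free energy of the ideal gas. They interpret $\rho_*$ as the superfluid density. A second order upper bound on $f$ was recently given in \cite{HJ26}, and exponential decay of correlations at higher temperatures is proved in \cite{SU09}.

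The function $\rho_*$ is continuous, but the true superfluid density $\rho_{\rm s}$ should not be. Nelson and Kosterlitz \cite{NK77} predicted that, whatever the interaction,
\begin{equation}\label{NK}
\rho_{\rm s}=0\qquad\text{or}\qquad \rho_{\rm s}\lambda^2\ge4,
\end{equation}
where $\lambda=\sqrt{4\pi\beta}$ is the thermal wavelength. In terms of the dimensionless stiffness $K=2\beta\rho_{\rm s}$, the second alternative reads $K\ge2/\pi$. This universal jump has been measured in helium films \cite{BR78}. In the dilute gas it has size $4\rho/\ln|\ln a^2\rho|$, which is too small to be resolved by \eqref{DMS}. It is the standard criterion for locating the transition, which is done by applying it to a classical field theory of the gas \cite{FH88,PRS01}. Such field theories have been derived from many-body Hamiltonians in finite volume \cite{LNR21,FKSS}.

Rigorous results on \eqref{NK} concern special models. Fr\"ohlich and Spencer \cite{FS81} proved that the classical XY and Villain models have a low temperature phase. Chayes \cite{C98} showed that the stiffness of the XY model is discontinuous. Lammers \cite{L22} proved a gap of universal but unspecified size for a class of height functions with an FKG property. Recent preprints identify the critical constant, together with the scaling limit, for discrete Gaussian height models \cite{O26a} and for the nearest-neighbor XY model \cite{O26b}. The prediction itself is more general than these results, since it refers only to the symmetry and the dimension.

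In this work we prove \eqref{NK}, with the predicted constant, for general short-range lattice models with a circle symmetry. We then deduce it for a class of quantum lattice Bose gases. To our knowledge this is the first proof of the inequality with this constant for a Hamiltonian of interacting bosons, and also for the $|\psi|^4$ theory. The continuum many-body Hamiltonian of \cite{DMS20} is not covered; see Remark~5.

\subsection{The model}

Let $\mathcal S$ be a standard Borel space with a $\sigma$-finite measure. We assume that the circle $\Rr/2\pi\Zz$ acts measurably on $\mathcal S$ and preserves this measure. A configuration is an element $\sigma\in\mathcal S^{\Zz^2}$. For a real or circle valued function $\phi$, we let $U_\phi\sigma$ be the configuration in which each $\sigma_x$ is rotated by $\phi(x)$. For real $\phi$ we write
\[
\partial_\phi f(\sigma)=\frac{\mathrm d}{\mathrm dt}f(U_{t\phi}\sigma)\Big|_{t=0}.
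\]
Distances on $\Zz^2$ are measured in the maximum norm.

An interaction is a translation covariant family of measurable real functions $\Phi_X(\sigma_X)$, indexed by the finite sets $X\subset\Zz^2$. It includes the factor $\beta$. We make two assumptions.
\begin{itemize}
\item[(A1)] Each $\Phi_X$ is invariant under constant rotations, and $\phi\mapsto\Phi_X(U_\phi\sigma)$ is of class $C^3$. There is a translation covariant family $g_X(\sigma_X)\ge0$, invariant under all $U_\phi$, with
\[
|\partial_{\phi_1}\cdots\partial_{\phi_k}\Phi_X|\le g_X\prod_{i=1}^k\|\phi_i\|_\infty,\qquad k=1,2,3 .
\]
\item[(A2)] There are $r_0\ge0$ and $\alpha>0$ such that, for $\diam X>r_0$, the function $g_X$ is constant and $|\Phi_X|\le g_X$. Moreover
\[
\sum_{X\ni0,\ \diam X>r_0}g_X\,e^{\alpha\diam X}<\infty .
\]
\end{itemize}
For finite $D\subset\Zz^2$ set
\[
H_D=\sum_{X\cap D\ne\emptyset}\Phi_X,\qquad
F_D=-\ln\int e^{-H_D}\de\sigma_D,\qquad
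G_D=\sum_{X\cap D\neq\emptyset}(1+\diam X)^3g_X .
\]
Thus $F_D$ is the free energy in $D$ as a function of the boundary condition $\sigma_{D^c}$. A \emph{Gibbs state} is a probability measure $\Pp$ under which $\sigma_D$ has conditional law $e^{F_D-H_D}\de\sigma_D$, given $\sigma_{D^c}$, for every finite $D$. We write $\Ee_D$ for the conditional expectation. The state is \emph{ergodic} if it is invariant and ergodic under translations. It is \emph{regular} if for every $t>0$ there is a constant $C_t$ with
\begin{equation}\label{regular}
\Ee\,e^{tG_D}\le e^{C_t|D|}\qquad\text{for all finite }D .
\end{equation}
Regularity is automatic if the $g_X$ are bounded. Here are three examples.
\begin{itemize}
\item[(a)] The classical field theory of the dilute Bose gas, as used in \cite{PRS01}. Here $\mathcal S=\Cc$ and the energy is
\[
\beta\sum_x\big(|\nabla\psi_x|^2-\mu|\psi_x|^2+\gamma|\psi_x|^4\big),\qquad \gamma>0,
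\]
with the lattice gradient. Tempered Gibbs states are regular by the superstability estimates of \cite{R76,LP76}.
\item[(b)] Planar spins with any smooth, rotation invariant interaction of finite range. Many-body and frustrated interactions are allowed.
\item[(c)] Quantum rotors, or Josephson junction arrays, at any positive temperature. Here $\mathcal S$ consists of the loops $\theta:[0,\beta]\to\Rr/2\pi\Zz$ with the Brownian loop measure, and $\Phi_{\{x,y\}}=-J\int_0^\beta\cos(\theta_x(s)-\theta_y(s))\de s$.
\end{itemize}

\subsection{The stiffness}

In the spirit of Fisher, Barber and Jasnow \cite{FBJ73}, we measure the response of the free energy to a twist of the boundary condition. For a function $f$ of the configuration, let $f'\in\Rr^2$ and $f''\in\Rr^{2\times2}$ be the gradient and the Hessian at $u=0$ of
\[
\Rr^2\ni u\mapsto f(U_{u\cdot x}\sigma).
\]
The vector $H_D'$ is the total current in $D$. We denote its fluctuation by $c_D=H_D'-\Ee_DH_D'$. Since rotations preserve $\mathrm d\sigma_D$,
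\begin{equation}\label{helicity}
F_D'=\Ee_DH_D',\qquad F_D''=\Ee_DH_D''-\Ee_D[c_Dc_D^T].
\end{equation}
This is the usual formula for the helicity modulus, a diamagnetic term minus the variance of the current. The \emph{bare stiffness} of a translation invariant state is $K_0=\Ee\sum_{X\ni0}\Phi_X''/|X|$.

\begin{prop}\label{prop:K}
Let $\Pp$ be a regular ergodic Gibbs state. There is a non-random symmetric matrix $K$ such that, along squares $D$ whose side tends to infinity,
\begin{equation}\label{limK}
|D|^{-1}F_D''\to K,\qquad |D|^{-1}\Ee_D[c_Dc_D^T]\to K_0-K\qquad\text{in }L^1(\Pp).
\end{equation}
\end{prop}

We call $K$ the \emph{stiffness} of $\Pp$. In an isotropic Bose gas, a phase gradient $u$ has free energy $\rho_{\rm s}|u|^2$ per unit area. This corresponds to $K=2\beta\rho_{\rm s}\mathbf 1$.

\subsection{The lattice Bose gas}

We consider bosons on $\Zz^2$ with at most $m$ particles per site. The annihilation operator acts as
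\[
b\,|n\rangle=\sqrt{n\big(1-(n-1)/m\big)}\;|n-1\rangle ,
\]
so it is the canonical one up to corrections of relative order $n/m$. The Hamiltonian in a finite set $\Lambda$ is
\begin{equation}\label{Hq}
\mathsf H_\Lambda=-\sum_{x\ne y}t(x-y)\,b_x^\dagger b_y+\frac12\sum_{x,y}v(x-y)\,n_x(n_y-\delta_{xy})-\mu\sum_xn_x .
\end{equation}
The functions $t$ and $v$ have finite support, $t(-x)=\overline{t(x)}$, and $v$ is real and even. No sign is assumed for either. We work in the regime
\begin{equation}\label{regime}
\beta\big(\|t\|_1+m\|v\|_1+|\mu|\big)\le c_0,
\end{equation}
where $c_0>0$ is a universal constant. For large $m$, the superfluid transition is expected when $\beta m\|t\|_1$, $\beta m^2\|v\|_1$ and $\beta m|\mu|$ are of order one. This lies well inside \eqref{regime}.

The one-site Hilbert space is the symmetric subspace of $(\Cc^2)^{\otimes m}$. Its coherent states $|\sigma_x\rangle$ are the $m$-th tensor powers of unit vectors, and they are labeled by the sphere \cite{L73}. We normalize the uniform measure so that $\int|\sigma_x\rangle\langle\sigma_x|\de\sigma_x=1$. The operators $e^{i\phi n_x}$ rotate the sphere about its axis.

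\begin{prop}\label{prop:coh}
If \eqref{regime} holds, there is a continuous interaction $\Phi$ on the sphere that satisfies (A1) and (A2), with all $g_X$ constant, such that
\begin{equation}\label{husimi}
\langle\sigma|e^{-\beta\mathsf H_\Lambda}|\sigma\rangle=\exp\Big(-\sum_{X\subset\Lambda}\Phi_X(\sigma)\Big)
\end{equation}
for every finite $\Lambda\subset\Zz^2$. For the Hamiltonian $\mathsf H_L$ on the torus of side $L$, every limit point of the probability measures proportional to $\langle\sigma|e^{-\beta\mathsf H_L}|\sigma\rangle\de\sigma$ is a translation invariant Gibbs state for $\Phi$.
\end{prop}

We call the ergodic Gibbs states of this $\Phi$ the \emph{phases} of the gas. Their stiffness has a direct quantum meaning, because \eqref{husimi} gives
\[
F_D=-\lim_{\Lambda\uparrow\Zz^2}\ln\frac{\Tr_D\langle\sigma_{\Lambda\setminus D}|e^{-\beta\mathsf H_\Lambda}|\sigma_{\Lambda\setminus D}\rangle}{\langle\sigma_{\Lambda\setminus D}|e^{-\beta\mathsf H_{\Lambda\setminus D}}|\sigma_{\Lambda\setminus D}\rangle}.
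\]
This is the free energy of the gas in $D$ with coherent state boundary conditions.

We also use the helicity modulus on the torus. Let $\mathsf H_L(u)$ be obtained by replacing $t(x)$ with $t(x)e^{-iu\cdot x}$. Then $K_L^{\rm per}$ is the Hessian of $-L^{-2}\ln\Tr e^{-\beta\mathsf H_L(u)}$ at $u=0$.

\subsection{Main theorems}

\begin{thm}[Nelson--Kosterlitz inequality]\label{thm:main}
Assume (A1) and (A2), and let $K$ be the stiffness of a regular ergodic Gibbs state. Then either $K=0$, or $K$ is positive definite and
\begin{equation}\label{main}
\sqrt{\det K}\ \ge\ \frac2\pi .
\end{equation}
\end{thm}

\begin{thm}[Lattice bosons]\label{thm:bose}
Assume \eqref{regime}. In every phase of the Bose gas \eqref{Hq}, either $K=0$, or $K$ is positive definite and satisfies \eqref{main}. Moreover, for all $u\in\Rr^2$,
\begin{equation}\label{per}
\limsup_{L\to\infty}\ u\cdot K_L^{\rm per}u\ \le\ \sup_{\rm phases}\ u\cdot Ku .
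\end{equation}
\end{thm}

\subsubsection*{Remarks}

\begin{enumerate}
\item For isotropic states, \eqref{main} is exactly \eqref{NK}. The constant $2/\pi$ is the value found at the critical point of the XY model in \cite{O26b}, where the stiffness is defined through the scaling limit. Theorem~\ref{thm:main} also excludes states that are stiff in one direction only.

\item There is a finite-size criterion. Suppose that the interaction has range $r_0$, and let $q$ be a square of side $\ell$. The proof of Proposition~\ref{prop:K} shows that
\[
K\le K^{(\ell)}:=K_0-(\ell+r_0)^{-2}\,\Ee[c_qc_q^T],\qquad K^{(\ell)}\to K .
\]
Hence $K=0$ if and only if $\det K^{(\ell)}<4/\pi^2$ for one $\ell$. In any family of states for which the $K^{(\ell)}$ depend continuously on the parameters, the superfluid region is therefore closed. The stiffness jumps at each of its boundary points.

\item By \eqref{limK} we have $K\le K_0$. In example (a), $K_0\le2\beta\,\Ee|\psi_0|^2\,\mathbf 1$. Thus this model is not superfluid if $\lambda^2\,\Ee|\psi_0|^2<4$, for any value of the coupling.

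\item If $t\ge0$, the diamagnetic inequality gives $K_L^{\rm per}\ge0$. Theorem~\ref{thm:bose} then says that $K_L^{\rm per}\to0$ unless some phase satisfies \eqref{main}. We prove no converse to \eqref{per}. Because of quantized circulation, the limit of $K_L^{\rm per}$ is expected to be slightly smaller than $K$ \cite{PS00}. The exact constant should therefore refer to $K$.

\item Three things are not proved here. We do not show that a given model has a superfluid phase. We do not show that equality holds in \eqref{main} at the transition, and in the present generality this should not be expected. Finally, we do not treat the continuum Bose gas, for which we lack a substitute for Proposition~\ref{prop:coh}.
\end{enumerate}

\subsubsection*{The proof strategy}

Kosterlitz and Thouless \cite{KT73} compare the energy $\pi K\ln L$ of a vortex with the entropy $2\ln L$ of its position. There are two obstacles to making this a proof. A general model comes with no definition of the vortices of a configuration. Moreover, the obvious trial state has energy $\pi K_0\ln L$, with the bare stiffness in place of the true one.

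We avoid the first obstacle by inserting vortices ourselves. We rotate a sample of the Gibbs state by the angle field of a vortex pair with random positions, and give the result to an observer. The information that the observer obtains about the positions is at most the relative entropy of the rotated state. Such relative entropies are familiar from proofs of the Mermin--Wagner theorem \cite{P81}.

We avoid the second obstacle by showing the observer only the spins on a sparse grid. This erases the response of the normal fluid inside the cells of the grid. The relative entropy drops to $\pi K\ln L$ per vortex.

The main step is to show that the observer can nevertheless locate the vortices if $K\neq0$. The stiffness measured in a small cell and in a large square are nearly equal. By \eqref{helicity}, this forces the total coarse-grained current in the large square to be almost determined by the spins outside it. Moving a vortex inside the square leaves those spins unchanged, but it changes the current by $2\pi K$ times the displacement, turned by a right angle. The position can thus be read off, one digit at a time. This yields the information $2\ln L$ per vortex, and so $2\le\pi K$.

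The extraction of rigidity from the convergence of a subadditive quantity is modeled on stochastic homogenization \cite{AKM19}. A different link between this transition and statistical reconstruction was found in \cite{GS23}.

\section{Proof of Theorem~\ref{thm:main}}

By rotation invariance we may subtract a constant from each $\phi_i$ in (A1). Thus $\|\phi_i\|_\infty$ can be replaced by the oscillation of $\phi_i$ on $X$. Reducing angles modulo $2\pi$, we also have
\begin{equation}\label{osc}
|\Phi_X(U_\phi\sigma)-\Phi_X(\sigma)|\le\pi g_X\qquad\text{for every }\phi .
\end{equation}

\subsection{A priori bounds}

\begin{lem}\label{lem:apriori}
For every finite nonempty $D$ there is a random variable $Y_D$ with $\Ee Y_D\le C|D|^3$ such that
\[
|\partial_{\phi_1}\cdots\partial_{\phi_k}F_D(U_\phi\sigma)|\le Y_D(\sigma)\prod_{i=1}^k\|\phi_i\|_\infty
\]
for $k=1,2,3$ and all $\phi$.
\end{lem}

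\begin{proof}
Let $\Ee_D^\phi$ denote expectation in the probability measure proportional to $e^{-H_D(U_\phi\sigma)}\de\sigma_D$. The derivatives in question are sums of joint cumulants of derivatives of $H_D$ in this measure. They are therefore bounded by $C\,\Ee_D^\phi(2+G_D)^3\prod_i\|\phi_i\|_\infty$.

Put $W=\ln\Ee_De^{(\pi+1)G_D}$. By \eqref{osc} and Jensen's inequality, the density of $\Ee_D^\phi$ with respect to $\Ee_D$ is at most $e^{\pi G_D+\pi\Ee_DG_D}$. Hence $\Ee_D^\phi e^{G_D}\le e^{2W}$, which also justifies differentiation under the integral. Since $(2+\ln x)^3$ is concave on $[1,\infty)$,
\[
\Ee^\phi_D(2+G_D)^3\le(2+2W)^3,\qquad \Ee(2+W)^3\le(2+\ln\Ee e^W)^3 .
\]
The claim follows from \eqref{regular}.
\end{proof}

\subsection{Existence of the stiffness}\label{sec:exist}

\begin{proof}[Proof of Proposition~\ref{prop:K}]
The terms $\Phi_X''$ for which $X$ meets both $D$ and $D^c$ contribute $O(|D|^{1/2})$ in $L^1$. The ergodic theorem therefore gives $|D|^{-1}H_D''\to K_0$ in $L^1$, and the same holds after applying $\Ee_D$. Fix a unit vector $u$ and set
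\[
V_D=\Ee_D(u\cdot c_D)^2,\qquad v_\ell=\ell^{-2}\,\Ee V_q ,
\]
where $q$ is a square of side $\ell$. By \eqref{helicity} and polarization, it suffices to show that $V_D/|D|$ converges in $L^1$ to a constant.

\emph{The sequence $v_\ell$ is bounded.} Choose $\phi$ with Lipschitz constant at most $C$, supported in a square $\hat q$ of side $5\ell$, and equal to $u\cdot x+\text{const}$ within distance $\ell$ of $q$. Since $F_{\hat q}(U_{t\phi}\sigma)$ does not depend on $t$,
\[
\Ee(\partial_\phi H_{\hat q})^2=\Ee\,\partial_\phi^2H_{\hat q}\le C\ell^2 .
\]
The difference $\partial_\phi H_{\hat q}-u\cdot H_q'$ has two kinds of terms. Those of the first kind do not depend on $\sigma_q$. Those of the second kind have $\diam X>\ell$, and for $\ell>r_0$ their sum is bounded uniformly by (A2). Hence $v_\ell\le C$.

\emph{Superadditivity.} If $q\subset D$, then $c_D-c_q$ does not depend on $\sigma_q$, and $\Ee_qc_q=0$. Therefore
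\begin{equation}\label{proj}
\Ee_D[(u\cdot c_D)(u\cdot c_q)]=\Ee_DV_q .
\end{equation}
Take a periodic array of squares of side $\ell$ with period $\ell+w$, where $w=\lceil\sqrt\ell\,\rceil$. Summing over those contained in $D$ and expanding $\Ee_D(u\cdot c_D-\sum_qu\cdot c_q)^2\ge0$, we obtain
\begin{equation}\label{super}
V_D\ge\sum_q\Ee_DV_q-\sum_{q\ne\tilde q}\Ee_D[(u\cdot c_q)(u\cdot c_{\tilde q})].
\end{equation}

To bound a term of the last sum, define $c^\circ_{\tilde q}$ like $c_{\tilde q}$, but with all $\Phi_X$ deleted for which $X$ meets both $q$ and $\tilde q$. Then $c^\circ_{\tilde q}$ does not depend on $\sigma_q$, so $\Ee_D[(u\cdot c_q)(u\cdot c^\circ_{\tilde q})]=0$. For large $\ell$, the deleted terms and their currents sum to at most
\[
\epsilon=C\ell^2e^{-\alpha\dist(q,\tilde q)/2}\le1 .
\]
They change the conditional density in $\tilde q$ by a factor between $e^{-2\epsilon}$ and $e^{2\epsilon}$. Thus $|c_{\tilde q}-c^\circ_{\tilde q}|\le C\epsilon(1+\Ee_{\tilde q}G_{\tilde q})$. As $\Ee G_q^2\le C\ell^4$, the last sum in \eqref{super} has $L^1$ norm at most $\delta_\ell|D|$, where
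\[
\delta_\ell=C\ell^6e^{-\alpha\sqrt\ell/4}\to0 .
\]

\emph{Convergence.} Average \eqref{super} over the $(\ell+w)^2$ translates of the array, and apply the ergodic theorem to $V_q$. This gives
\[
\limsup_{D}\ \Ee\Big[\frac{\ell^2v_\ell}{(\ell+w)^2}-\frac{V_D}{|D|}\Big]_+\le\delta_\ell .
\]
With $v=\limsup_\ell v_\ell$ it follows that $\Ee[v-V_D/|D|]_+\to0$. Since also $\limsup_D\Ee V_D/|D|\le v$, we conclude that $V_D/|D|\to v$ in $L^1$.
\end{proof}

If the interaction has range $r_0$, we may take $w=r_0$. The last sum in \eqref{super} then vanishes, which proves the inequality in Remark~2.

\subsection{Choice of scales and reduction to finite range}

Fix a positive definite matrix $K_1\ge K$ and let $\kappa=\sqrt{\det K_1}$. We shall prove that
\begin{equation}\label{goal}
\rank K\le\pi\kappa .
\end{equation}
Set $A=(K_1/\kappa)^{-1/2}$ and use $z=Ax\in\Rr^2\cong\Cc$ as a coordinate. Then
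\begin{equation}\label{coord}
\mathrm dz=\mathrm dx,\qquad \nabla_x\phi=A\nabla_z\phi,\qquad \nabla_x\phi\cdot K_1\nabla_x\phi=\kappa|\nabla_z\phi|^2 .
\end{equation}
We write $B(a,R)$ for the disk $\{|z-a|\le R\}$.

Let $M\ge12$ and $N$ be large integers. From now on, constants $C$ may depend on the model, the state and $K_1$, but not on $M$ or $N$. The symbol $o(\cdot)$ refers to the limit $N\to\infty$ at fixed $M$. We define
\[
w=N^2,\qquad \ell=N^3,\qquad p=\ell+2w,\qquad R_n=p^8M^{N-n}\quad(0\le n\le N).
\]
Tile $\Zz^2$ by squares $Q$ of side $p$, called \emph{blocks}. The concentric square $q=q(Q)$ of side $\ell$ is the \emph{cell} of $Q$. Let $\Lambda$ be a square of side at most $CR_0$ that is a union of blocks and contains the lattice points of $B(0,100R_0)$.

Delete from the interaction all $\Phi_X$ such that $X$ meets $\Lambda$ and $\diam X>w$. For large $N$, the deleted terms satisfy
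\[
\epsilon_N:=\sum_{\rm deleted}(1+\diam X)^3g_X\le C|\Lambda|e^{-\alpha N^2/2},\qquad\text{so that}\qquad \epsilon_N|\Lambda|\to0 .
\]
Multiply $\Pp$ by $\exp(\sum_{\rm deleted}\Phi_X)$ and normalize. The result is a Gibbs state for the truncated interaction. This operation changes $\Pp$, and each conditional density, by a factor between $e^{-2\epsilon_N}$ and $e^{2\epsilon_N}$. It changes $F_D''$ and $\Ee_D[c_Dc_D^T]$ by at most $C\epsilon_N\Ee_D(1+G_D)^2$. The mean of this quantity is at most $C\epsilon_N|D|^2$.

\emph{For the rest of this section all symbols refer to the truncated model.} The bound \eqref{regular} and Lemma~\ref{lem:apriori} remain valid. By Proposition~\ref{prop:K} and the estimates just made,
\begin{equation}\label{unif}
\Ee\big||D|^{-1}F_D''-K\big|=o(1),\qquad |D|^{-1}\Ee|c_D|^2=\operatorname{tr}(K_0-K)+o(1),
\end{equation}
uniformly over squares $D\subset\Lambda$ of side at least $\ell$. Translation invariance will not be used again.

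\subsection{Coarse graining}

Let $\mathcal G$ be the complement in $\Zz^2$ of the cells in $\Lambda$. This is the grid that the observer sees. Any remaining $X$ that meets a cell $q(Q)\subset\Lambda$ is contained in $Q$. Hence these cells are conditionally independent given $\sigma_{\mathcal G}$. For $Q\subset\Lambda$ define
\[
h_Q=F_{q(Q)}+\sum_X\Phi_X ,
\]
where the sum runs over the remaining $X\subset\mathcal G$ whose lexicographically first point lies in $Q$. The function $h_Q$ is invariant under constant rotations. It depends only on the spins of $\mathcal G$ within distance $w$ of $Q$.

Since $|Q\setminus q|\le4wp=o(p^2)$, \eqref{unif} implies
\begin{equation}\label{hQ}
\max_{Q\subset\Lambda}\ \Ee\big|p^{-2}h_Q''-K\big|=o(1).
\end{equation}
Furthermore, $h_Q$ obeys the derivative bounds of Lemma~\ref{lem:apriori} with a random variable $Y_Q$ satisfying $\Ee Y_Q\le Cp^6$.

Let $\nu$ be the law of $\sigma_{\mathcal G}$, and let $\nu_\phi$ be its image under $U_\phi$. Suppose that $\phi$ vanishes outside $B(0,90R_0)$. After the cells have been integrated out, the spins of $\mathcal G$ in this disk have conditional density proportional to $\exp(-\sum_Qh_Q)$. The reference measure is invariant under $U_\phi$. The relative entropy is therefore
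\begin{equation}\label{relent}
S(\nu_\phi|\nu)=\sum_{Q\subset\Lambda}\Ee\big[h_Q(U_\phi\sigma)-h_Q(\sigma)\big].
\end{equation}

We need two Taylor expansions. Let $x_Q$ be the center of $Q$. Suppose that $\phi$ is circle valued and smooth on the square of side $2p$ centered at $x_Q$. Suppose also that $|\nabla\phi|\le C/r$ and $|\nabla^2\phi|\le C/r^2$ there, for some $r\ge p$. On this square $\phi$ has a real lift, which equals
\[
\text{const}+u_Q\cdot(x-x_Q)+O(p^2/r^2),\qquad u_Q=\nabla_x\phi(x_Q).
\]
The linear term is $O(p/r)$. The derivative bounds give
\begin{align}
\tfrac12\big[h_Q(U_\phi\sigma)+h_Q(U_{-\phi}\sigma)\big]-h_Q(\sigma)&=\tfrac12\,u_Q\cdot h_Q''(\sigma)\,u_Q+O(Y_Q\,p^3r^{-3}),\label{T1}\\
h_Q'(U_\phi\sigma)-h_Q'(\sigma)&=h_Q''(\sigma)\,u_Q+O(Y_Q\,p^3r^{-2}).\label{T2}
\end{align}

\subsection{Inserting two vortices}

For $a\in\Cc$ let $\theta_a(z)=\arg(z-a)\in\Rr/2\pi\Zz$, with $\theta_a(a)=0$. Fix a smooth function $\chi$ that equals $1$ on $[0,2]$ and $0$ on $[3,\infty)$. For $|b-a|\le R$ define the circle valued function
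\[
\psi_{a,b,R}(z)=\begin{cases}\theta_b(z)-\theta_a(z),&|z-a|\le2R,\\[1mm]
\chi\big(|z-a|/R\big)\Arg\dfrac{z-b}{z-a},&|z-a|>2R,\end{cases}
\]
where $\Arg$ is the principal branch. This function is smooth away from $a$ and $b$, and it vanishes outside $B(a,3R)$. Adding it to $\theta_a$ moves the vortex from $a$ to $b$.

It has a compactly supported real representative that jumps by $2\pi$ across the segment $[a,b]$. The distributional gradient of this representative has integral zero. For the gradient of the circle valued function this gives
\begin{equation}\label{dipole}
\int\nabla_z\psi_{a,b,R}\de z=-2\pi i\,(b-a).
\end{equation}

Let the \emph{digits} $\xi_n^\pm$, $1\le n\le N$, be uniformly distributed on
\[
\{0,\dots,M-1\}+i\,\{0,\dots,M-1\}.
\]
They are independent of each other and of $\sigma$. We write $\xi$ for the whole family, and set
\[
z_0^\pm=\pm10R_0,\qquad z_n^\pm=z_{n-1}^\pm+\tfrac12R_n\xi_n^\pm .
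\]
Then $|z_k^\pm-z_n^\pm|\le R_n/\sqrt2$ for $k\ge n$. Define
\[
\psi_n^\pm=\psi_{z_{n-1}^\pm,\,z_n^\pm,\,R_{n-1}},\qquad
\phi_n=\psi_{z_0^-,\,z_0^+,\,20R_0}+\sum_{k=1}^n(\psi_k^+-\psi_k^-),\qquad
\Psi_n^\pm=\sum_{k=n+1}^N\psi_k^\pm .
\]
Thus $\phi_n$ is determined by the digits up to level $n$, and
\[
\phi:=\phi_N=\phi_n+\Psi_n^+-\Psi_n^-
\]
has a vortex at $z_N^+$ and an antivortex at $z_N^-$. It vanishes outside $B(0,70R_0)$.

\begin{lem}\label{lem:geom}
The following hold for all values of the digits and for $j=1,2$.
\begin{itemize}
\item[(i)] Let $r(z)=\min_\pm|z-z_N^\pm|$. Then $|\nabla^j\phi|\le Cr^{-j}$, and
\[
\int_{r\ge R_N}|\nabla_z\phi|^2\de z\le N(4\pi\ln M+C).
\]
\item[(ii)] The function $\Psi_n^\pm$ vanishes outside $B(z_n^\pm,3R_n)$. It satisfies
\[
|\nabla^j\Psi_n^\pm|\le C\big(|z-z_n^\pm|^{-j}+|z-z_N^\pm|^{-j}\big),\qquad
\int\nabla_z\Psi_n^\pm\de z=-2\pi i\,(z_N^\pm-z_n^\pm).
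\]
\end{itemize}
\end{lem}

\begin{proof}
We drop the superscript $\pm$. Since $M\ge12$, we have $B(z_k,3R_k)\subset B(z_{k-1},R_{k-1})$. Consequently the sum $\Theta_n=\theta_{z_n}+\Psi_n$ telescopes, as follows.
\begin{itemize}
\item Outside $B(z_n,3R_n)$ it equals $\theta_{z_n}$.
\item On $B(z_{k-1},2R_{k-1})\setminus B(z_k,3R_k)$ it equals $\theta_{z_k}$, for $n<k<N$.
\item On $B(z_{N-1},2R_{N-1})$ it equals $\theta_{z_N}$.
\item On the remaining annuli $2R_k\le|z-z_k|\le3R_k$, $n\le k<N$, its derivatives of order $j$ are $O(R_k^{-j})$.
\end{itemize}
In each case $|\nabla^j\Theta_n|\le C|z-z_N|^{-j}$. Together with \eqref{dipole}, this proves (ii).

Each of the $N$ levels contributes at most $2\pi\ln M+C$ to the integral of $|\nabla_z\Theta_0|^2$ over $B(z_0,3R_0)\setminus B(z_N,R_N)$. On $B(z_0^\pm,3R_0)$ we have $\phi=\pm(\Theta_0^\pm-\theta_{z_0^\mp})$. There the second term has derivatives $O(R_0^{-j})$, so it changes the integral by $O(1)$. Outside these two disks, $\phi=\phi_0$ has derivatives $O(R_0^{-j})$ and is supported in $B(0,70R_0)$. This proves (i).
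\end{proof}

\subsection{The relative entropy of the vortex pair}

\begin{lem}\label{lem:cost}
Uniformly in the digits,
\[
\tfrac12\big[S(\nu_\phi|\nu)+S(\nu_{-\phi}|\nu)\big]\le N(2\pi\kappa\ln M+C)+o(N).
\]
\end{lem}

\begin{proof}
We use \eqref{relent}. Call a block \emph{far} if $r(Ax_Q)\ge2R_N$, and \emph{near} otherwise.

For far blocks we apply \eqref{T1}. The expected error terms sum to at most
\[
C\sum_{Q\text{ far}}p^9\,r(Ax_Q)^{-3}\le Cp^7/R_N=o(1).
\]
By \eqref{hQ}, \eqref{coord} and $K\le K_1$, the expected main terms sum to at most
\[
\tfrac12(\kappa+o(1))\sum_{Q\text{ far}}p^2\,|\nabla_z\phi(Ax_Q)|^2 .
\]
By Lemma~\ref{lem:geom}(i), this Riemann sum is at most $N(4\pi\ln M+C)+Cp/R_N$. The far blocks thus contribute at most $N(2\pi\kappa\ln M+C)+o(N)$.

For near blocks we return to the microscopic interaction. Jensen's inequality gives
\[
F_q(U_{\pm\phi}\sigma)-F_q(\sigma)\le\Ee_q\big[H_q(U_{\pm\phi}\sigma)-H_q(\sigma)\big].
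\]
The near blocks therefore contribute at most the sum of the expectations of
\[
\Delta_X=\tfrac12\big[\Phi_X(U_\phi\sigma)+\Phi_X(U_{-\phi}\sigma)\big]-\Phi_X(\sigma),
\]
taken over the sets $X$ whose first point $x$ lies in a near block. We claim that
\[
|\Delta_X|\le Cg_X\,(1+\diam X)^2\,(1+r(Ax))^{-2}.
\]
Suppose first that $r(Ax)\ge C(1+\diam X)$, with $C$ large. Then $\phi$ has a lift on $X$ with oscillation at most $C\diam X/r(Ax)$, and (A1) applies. In the opposite case we use \eqref{osc}. Summing over $X$, we find that the near blocks contribute at most $C\ln R_N=O(\ln N)$.
\end{proof}

Choose the sign $\varepsilon\in\{1,-1\}$ for which the average of $S(\nu_{\varepsilon\phi}|\nu)$ over the digits is smaller. The observer receives
\[
\tau=(U_{\varepsilon\phi}\sigma)_{\mathcal G}.
\]
Given $\xi$, it has law $\nu_{\varepsilon\phi}$. Let $\bar\nu$ be its unconditional law. The mutual information of $\xi$ and $\tau$ satisfies
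\begin{equation}\label{upper}
I(\xi;\tau)=\Ee\,S(\nu_{\varepsilon\phi}|\nu)-S(\bar\nu|\nu)\le N(2\pi\kappa\ln M+C)+o(N).
\end{equation}

\subsection{Locating the vortices}

\begin{lem}\label{lem:decode}
Let $M$ be sufficiently large, and let $1\le n<N$. There are $\Rr^2$-valued functions $\hat T_n^\pm$ of $\tau$ and of the digits up to level $n$ such that
\[
\Ee\Big|\hat T_n^\pm-2\pi KA\big[i(z_N^\pm-z_n^\pm)\big]\Big|=o(R_n),
\]
uniformly in $n$.
\end{lem}

\begin{proof}
We treat the sign $+$ and estimate the expectation at fixed digits. Write $\Psi=\Psi_n^+$. Let $D\subset\Lambda$ be a square of side at most $CR_n$ that is a union of blocks and contains the lattice points of $B(z_n^+,4R_n)$. We choose it as a function of $z_n^+$. For large $M$, the $w$-neighborhood of $D$ does not meet the support of $\Psi_n^-$. Define
\[
T=c_D-\sum_{Q\subset D}c_{q(Q)} .
\]

\emph{Step 1: $T$ is a function of the spins on the grid.} By \eqref{helicity},
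\begin{equation}\label{Tform}
T=\sum_{Q\subset D}F_{q(Q)}'+\sum_{\substack{X\subset\mathcal G\\X\cap D\ne\emptyset}}\Phi_X'-F_D'
=\sum_{Q\subset D}h_Q'+T_\partial .
\end{equation}
Here $T_\partial$ consists of $-F_D'$ and of the currents $\Phi_X'$ for which $X$ meets $D$ but has its first point outside $D$. It depends only on spins that are within distance $w$ of both $D$ and $D^c$. These spins belong to $\mathcal G$, and they are not affected by $U_{\pm\Psi}$.

\emph{Step 2: $T$ is small in equilibrium.} Distinct cells are conditionally independent, so $\Ee[c_q\cdot c_{\tilde q}]=0$ for $q\ne\tilde q$. By \eqref{proj}, $\Ee[c_D\cdot c_q]=\Ee|c_q|^2$. Using \eqref{unif} for both $D$ and the cells, and $\ell/p\to1$, we obtain
\begin{equation}\label{Tsmall}
\Ee|T|^2=\Ee|c_D|^2-\sum_{Q\subset D}\Ee|c_{q(Q)}|^2=o(R_n^2).
\end{equation}

\emph{Step 3: $T$ responds to the displacement of the vortex.} By Step 1,
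\[
T(U_{\varepsilon\Psi}\sigma)-T(\sigma)=\sum_{Q\subset D}\big[h_Q'(U_{\varepsilon\Psi}\sigma)-h_Q'(\sigma)\big].
\]
A bounded number of blocks lie within distance $Cp$ of $z_n^+$ or $z_N^+$. Each of them contributes at most $CpY_Q$, whose mean is at most $Cp^7$.

For the other blocks we use \eqref{T2} and Lemma~\ref{lem:geom}(ii). The error terms have total mean at most $Cp^7\ln R_n$. The main terms are $\varepsilon h_Q''\,\nabla_x\Psi(x_Q)$. Since $\sum_Qp^2|\nabla_x\Psi(x_Q)|\le CR_n$, \eqref{hQ} allows us to replace $h_Q''$ by $p^2K$, with an error $o(R_n)$ in $L^1$. The resulting Riemann sum differs from $\varepsilon K\int\nabla_x\Psi\de x$ by at most $Cp\ln R_n$.

Because $R_n\ge p^8$, all these errors are $o(R_n)$. With \eqref{coord}, Lemma~\ref{lem:geom}(ii) and \eqref{Tsmall}, we conclude that
\[
\Ee\Big|T(U_{\varepsilon\Psi}\sigma)+2\pi\varepsilon KA\big[i(z_N^+-z_n^+)\big]\Big|=o(R_n).
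\]

\emph{Step 4: the observer can evaluate this quantity.} The digits up to level $n$ determine $\phi_n$ and $D$. On the part of $\mathcal G$ within distance $w$ of $D$, we have $U_{-\varepsilon\phi_n}\tau=U_{\varepsilon\Psi}\sigma$. Hence $\hat T_n^+=-\varepsilon\,T(U_{-\varepsilon\phi_n}\tau)$ has the required property. The sign $-$ is treated in the same way, with $-\varepsilon$ in place of $\varepsilon$ in front of $\Psi$ and $T$.
\end{proof}

\subsection{Final bound}

Let $\varrho=\rank K$ and $1\le n<N$. We have
\[
\big|z_N^\pm-z_n^\pm-\tfrac12R_{n+1}\xi_{n+1}^\pm\big|\le R_{n+1},\qquad R_n=MR_{n+1}.
\]
By Lemma~\ref{lem:decode} and Markov's inequality, with probability $1-o(1)$,
\begin{equation}\label{list}
\Big|\frac{\hat T_n^\pm}{\pi R_{n+1}}-KA\big[i\xi_{n+1}^\pm\big]\Big|\le C .
\end{equation}
The real linear map $\zeta\mapsto KA[i\zeta]$ has rank $\varrho$. For a given value of $\hat T_n^\pm$, at most $CM^{2-\varrho}$ digits are therefore compatible with \eqref{list}.

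We now apply Fano's argument \cite{CT06}, that is, we condition on whether \eqref{list} holds. For the conditional Shannon entropy $\mathcal H$ this gives
\[
\mathcal H\big(\xi_{n+1}^\pm\,\big|\,\tau,(\xi_k^+,\xi_k^-)_{k\le n}\big)\le\ln2+\ln\big(CM^{2-\varrho}\big)+o(1)\ln M^2 .
\]
The two digits at level $1$ have total entropy $4\ln M$, and $\mathcal H(\xi)=4N\ln M$. The chain rule thus yields
\begin{equation}\label{lower}
I(\xi;\tau)=\mathcal H(\xi)-\mathcal H(\xi|\tau)\ge2(N-1)\big(\varrho\ln M-C-o(1)\big).
\end{equation}
Combining \eqref{upper} and \eqref{lower}, dividing by $2N$ and letting $N\to\infty$, we find
\[
\varrho\ln M\le\pi\kappa\ln M+C .
\]
Since $C$ does not depend on $M$, this proves \eqref{goal}.

If $K$ is positive definite, take $K_1=K$. Then \eqref{goal} is \eqref{main}. Otherwise take $K_1=[K]_++\eta\mathbf 1$ and let $\eta\downarrow0$. In this case $\kappa\to0$, so \eqref{goal} forces $K=0$. This completes the proof of Theorem~\ref{thm:main}. \qed

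\section{Proof of Theorem~\ref{thm:bose}}

\subsection{Coherent states}

The expansion below is a standard high temperature expansion; compare \cite{DMNS15}. It applies here because the two-level systems that make up a site are weakly coupled, even when the gas is far from its high temperature phase.

\begin{proof}[Proof of Proposition~\ref{prop:coh}]
Place $m$ two-level systems $i=(x,s)$, $1\le s\le m$, at each site. Denote their lowering operators by $a_i$. On the symmetric subspace,
\[
b_x=m^{-1/2}\sum_sa_{(x,s)},\qquad n_x=\sum_sa_{(x,s)}^\dagger a_{(x,s)} .
\]
These formulas extend $\mathsf H_\Lambda$ to an operator $\sum_e\mathsf h_e$ on the full tensor product. Here $e$ runs over sets of one or two systems. Each $\mathsf h_e$ is self-adjoint and conserves the particle number, and
\[
\beta\sum_{e\ni i}\|\mathsf h_e\|\le2c_0 .
\]
The extension leaves the symmetric subspace invariant, and $|\sigma\rangle$ is a product state of the two-level systems.

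Replacing $\sigma$ by $U_\phi\sigma$ amounts to multiplying $t(x-y)$ by $e^{-i(\phi(x)-\phi(y))}$. We allow complex $\phi$ with $\|\operatorname{Im}\phi\|_\infty\le1$. The modified terms then obey bounds $\beta\|\mathsf h_e\|\le\eta_e$ with $\sum_{e\ni i}\eta_e\le Cc_0$, uniformly in $\phi$.

Expand the exponential, and collect the monomials according to the set $\Gamma$ of terms that occur in them. Their total contribution is
\[
\zeta(\Gamma)=\sum_{\Gamma'\subset\Gamma}(-1)^{|\Gamma\setminus\Gamma'|}\Big\langle\sigma\Big|\exp\Big(-\beta\sum_{e\in\Gamma'}\mathsf h_e\Big)\Big|\sigma\Big\rangle,
\qquad
|\zeta(\Gamma)|\le\bar\zeta(\Gamma):=\prod_{e\in\Gamma}(\exp\eta_e-1).
\]
Since $|\sigma\rangle$ is a product state, $\zeta(\Gamma)$ factorizes over the connected components of $\Gamma$. The left side of \eqref{husimi} is therefore the partition function of a polymer model. Its polymers are the connected sets of terms. Two polymers are compatible if they have no two-level system in common.

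Choose $c_0$ so small that $\sum_{e\ni i}\exp(3)\,(\exp\eta_e-1)\le\frac12\ln2$. Let $f_k$ be one plus the supremum over $i$ of the sum of $\bar\zeta(\Gamma)\exp(3|\Gamma|)$, taken over polymers that involve $i$ and have at most $k$ terms. Removing the terms that contain $i$ gives $f_{k+1}\le\exp(\frac12f_k\ln2)$. As $f_0=1$, it follows that $f_k\le2$ for all $k$.

A polymer $\Gamma$ involves at most $2|\Gamma|$ systems. The bound $f_k\le2$ is therefore the Koteck\'y--Preiss condition for the weights $\bar\zeta(\Gamma)\exp|\Gamma|$, with the number of systems in $\Gamma$ as the size function. By \cite[Theorem~5.4]{FV17}, the logarithm of the partition function is an absolutely convergent sum over clusters $(\Gamma_1,\dots,\Gamma_k)$. More precisely, with $\varphi$ the Ursell coefficients,
\[
\sum_{\text{clusters involving }i}|\varphi(\Gamma_1,\dots,\Gamma_k)|\prod_{j=1}^k\bar\zeta(\Gamma_j)\exp|\Gamma_j|\le1 .
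\]

Let $-\Phi_X$ be the sum over the clusters whose systems occupy exactly the sites of $X$. This function is real for real $\phi$, continuous, independent of $\Lambda\supset X$, and invariant under constant rotations. It satisfies \eqref{husimi}. If $r$ is the range of $t$ and $v$, then $\diam X\le r\sum_j|\Gamma_j|$. The last display thus gives the exponential decay required in (A2), uniformly for complex $\phi$. Cauchy's estimates give (A1).

The same expansion applies on the torus, with a twist $u$ in a fixed complex neighborhood of the origin. It gives
\begin{equation}\label{torus}
\langle\sigma|e^{-\beta\mathsf H_L(u)}|\sigma\rangle=\exp\Big(-\sum_X\Phi^L_X(\sigma;u)\Big).
\end{equation}
The terms $\Phi^L_X$ and their first two derivatives in $u$ decay exponentially in $\diam X$, uniformly in $L$. For $\diam X<L/4$ and large $L$, we have $\Phi^L_X(\sigma;u)=\Phi_X(U_{u\cdot x}\sigma)$ in local coordinates. In particular, the conditional densities on the torus converge uniformly to those of $\Phi$, which are continuous. Hence every limit point is a translation invariant Gibbs state for $\Phi$.
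\end{proof}

The first assertion of Theorem~\ref{thm:bose} now follows from Theorem~\ref{thm:main}.

\subsection{Periodic boundary conditions}

It remains to prove \eqref{per}, and we may assume that $|u|=1$. Let $\Pp_L$ be the probability measure proportional to \eqref{torus} at zero twist. Pass to a subsequence along which the upper limit in \eqref{per} is attained and $\Pp_L$ converges weakly to some $\Pp$.

The trace of $e^{-\beta\mathsf H_L(u)}$ is the integral of \eqref{torus} over $\sigma$. Therefore
\[
L^2\,u\cdot K_L^{\rm per}u=\Ee_L\ddot H-\operatorname{Var}_L\dot H ,
\]
where the dots denote derivatives of $\sum_X\Phi_X^L(\sigma;su)$ with respect to $s$ at $s=0$.

The inequality \eqref{super} holds on the torus, with $D$ the whole torus and the currents given by \eqref{torus}. So does the bound on its last sum, since only the decay of the interaction was used. For a fixed square $q$ of side $\ell$, the function $c_q$ on the torus converges uniformly to the continuous function $c_q$ on $\Zz^2$. Letting $L\to\infty$, we obtain
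\[
\lim u\cdot K_L^{\rm per}u\le u\cdot K_0(\Pp)\,u-\frac{\Ee(u\cdot c_q)^2}{(\ell+\lceil\sqrt\ell\,\rceil)^2}+\delta_\ell .
\]
The right side is affine in $\Pp$, and $\Pp$ is a mixture of ergodic Gibbs states \cite[Chapter~14]{G11}. The bound $v_\ell\le C$ of Section~\ref{sec:exist} is uniform over these states, because the $g_X$ are constants. By Proposition~\ref{prop:K} and dominated convergence, the right side converges as $\ell\to\infty$ to the average of $u\cdot Ku$ over the mixture. This proves \eqref{per}. \qed

\end{document}
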